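# Quartic del Pezzo Surfaces over a Local Field Have Finitely Many Stable Birational Types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, over a local field of characteristic zero, the stable birational type of a quartic del Pezzo surface is locally constant and takes only finitely many values. We also show that all geometrically rational real surfaces with two real components are stably birational. In particular, birational cancellation fails for real surfaces.

## 1. Introduction

Two complex surfaces that become birational after multiplication by a projective space are birational already. Over other fields this cancellation property may fail: A. Beauville, J.-L. Colliot-Thélène, J.-J. Sansuc, and P. Swinnerton-Dyer [BCSS] found irrational surfaces that are stably rational. There are no such surfaces over $\mathbb R$, since, by A. Comessatti [Co], a geometrically rational real surface with nonempty connected real part is rational. When the real part has two components, however, the birational type has a modulus, the cross-ratio of the four singular fibers of a conic bundle. We prove that this modulus disappears after stabilization. Thus, cancellation fails over $\mathbb R$, and smooth real cubic surfaces form exactly two stable birational classes. More generally, we prove that the quartic del Pezzo surfaces over any local field of characteristic zero form finitely many stable birational classes, all of them open.

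The birational theory of these surfaces is well developed. For instance, two quartic del Pezzo surfaces of Picard rank one are birational only if they are isomorphic (C. Shramov and A. Trepalin [ST]; see also A. Elagin [El]). The stable theory has mostly dealt with one class, that of the plane. Its main tool is the universal torsor of Colliot-Thélène and Sansuc [CS2]. Recently Yu. Tschinkel and Zh. Zhang [TZ] proved that a universal torsor over a quartic del Pezzo surface is rational if it has a rational point, and deduced a criterion for stable rationality. We have not found in the literature a stable classification of the other surfaces, even for real cubics.

As in [BCSS], we compare two birational descriptions of one torsor. Here the torsor lives on the product of two different surfaces, and the main task is to find rational sections of its projections to both factors.

*Remark.* We do not classify real surfaces with three or more components. The difficulty is the rationality of the torsors: for conic bundles with six or more singular fibers it can fail over other fields (F. Scavia, Tschinkel, and Zhang [STZ]).

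## 2. Main Results

### 2.1. Basic definitions

All fields have characteristic zero. A *local field* is $\mathbb R$, $\mathbb C$, or a finite extension of $\mathbb Q_p$. We write $X\sim X'$ if $X$ and $X'$ are birational over the ground field, and call them *stably birational* if $X\times\mathbb P^n\sim X'\times\mathbb P^{n'}$ for some $n,n'$. A *quartic del Pezzo surface* is a smooth complete intersection of two quadrics in $\mathbb P^4$; it need not have a rational point. The topology of a local field induces a topology on the set of pairs of quadratic forms defining such surfaces.

**2.2. Main theorem.** *Let $k$ be a local field. The relation $X\times\mathbb P^9\sim X'\times\mathbb P^9$ divides the quartic del Pezzo surfaces over $k$ into finitely many classes, and each class is open.*

Over $\mathbb R$ the classes can be listed.

**2.3. Real surfaces.** *Let $X$ and $X'$ be smooth projective geometrically rational real surfaces whose real parts have at most two connected components. They are stably birational if and only if the numbers of components are equal. In this case $X\times\mathbb P^4\sim X'\times\mathbb P^4$.*

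*Remark.* A surface with two components is birational to one of the surfaces
$$X_a:\quad x^2+y^2=(z-a_1)(z-a_2)(z-a_3)(z-a_4),\qquad a_1<a_2<a_3<a_4,$$
and $X_a\sim X_{a'}$ only if the sets $\{a_i\}$ and $\{a'_i\}$ are projectively equivalent; see [Co], [K1, §§3–4], [BM]. Hence, a single stable class contains a continuum of birational classes. By 2.2 and [ST], the same holds for the class of any $p$-adic quartic del Pezzo surface of Picard rank one, since nearby surfaces also have rank one and depend on two moduli.

*Remark.* Theorem 2.3 is false over the field of real Puiseux series, see 3.3. Consequently, the birational maps that it provides have unbounded degree.

### 2.4. Plan of the proof

Theorem 2.3 is proved in Section 3. The proof is elementary, does not use [TZ], and serves as a model for the general case.

For Theorem 2.2, we substitute rational functions for the parameter of the pencil of quadrics. In Section 4 we show that, up to certain *admissible* substitutions, there are finitely many pencils. Section 5 studies torsors over a single surface. In Section 6 we show that an admissible substitution preserves the stable birational type.

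### 2.5. More notation

**2.5.1.** Let $A$ be an étale $k$-algebra of degree $5$ and $\delta\in A^*$. An element $\theta\in A$ is a *generator* if its images $\theta_1,\dots,\theta_5\in\bar k$ are distinct. Put
$$q_z(u)=\operatorname{Tr}_{A/k}\bigl(\delta(z-\theta)u^2\bigr),\qquad p(z)=\prod_i(z-\theta_i),$$
and let $b_z$ be the symmetric bilinear form with $b_z(u,u)=q_z(u)$. The base locus $X_\theta\subset\mathbb P(A)$ of the pencil $q_z$ is a quartic del Pezzo surface.

As is well known, every such surface arises in this way. Indeed, choose a nondegenerate form in the pencil and express a second form by a self-adjoint operator $\theta$. Smoothness means that the eigenvalues of $\theta$ are distinct, and then the underlying space is a free module of rank one over $A=k[\theta]$. The element $\delta$ matters only modulo squares, so a local field admits finitely many pairs $(A,\delta)$.

**2.5.2.** Substituting $z=\theta$, we obtain a form $q_\theta$ over $A$. Its nondegenerate part $\bar q$ has rank $4$. Put $\varepsilon=\det\bar q$ and $\tilde A=A[t]/(t^2-\varepsilon)$, and let $N$ be the norm from $\tilde A$ to $A$. For a field $F\supset k$, put $A_F=A\otimes F$ and
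$$\Gamma(F)=A_F^*\big/F^*N(\tilde A_F^*).$$
This group has exponent $2$. Equality in it is denoted by $\equiv$.

**2.5.3.** We use the following known results, valid over any field $F$ of characteristic zero.

1. A universal torsor over a quartic del Pezzo surface is rational (of dimension $8$) if it has an $F$-point [TZ, Theorem 1.1].
2. If a quartic del Pezzo surface has an $F$-point, its $F$-points are Zariski dense [Ma, Theorems 29.4 and 30.1].
3. One has $X_\theta(F)\ne\varnothing$ if and only if $q_z$ is isotropic over $F(z)$ (Amer and Brumer, see [Br]). A form that is isotropic over an extension of odd degree is isotropic (Springer, see [La]).
4. An element of the Witt group $W(F(z))$ whose second residues at all closed points of $\mathbb A^1$ vanish comes from $W(F)$ (Milnor, see [La]).
5. Let $Z$ be a smooth projective geometrically rational variety, $y\in Z(F)$, and $S$ a torus. Each Galois homomorphism $\widehat S\to\operatorname{Pic}\bar Z$ is the type of a unique $S$-torsor over $Z$ trivial at $y$ [CS2, Theorem 1.5.1]. Evaluating an $S$-torsor at closed points and taking corestrictions defines a homomorphism $\mathrm{CH}_0(Z)\to H^1(F,S)$ [CS1, Proposition 12].

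## 3. Real Surfaces

In this section $N(w)=w\bar w$. We start with a classical fact on monotone interpolation.

**3.1. Lemma.** *Given $a_1<\dots<a_4$ and $a'_1<\dots<a'_4$, there are polynomials $\varphi\in\mathbb R[z]$ and $g_i\in\mathbb C[z]$ such that $\varphi(z)-a'_i=(z-a_i)N(g_i(z))$ for all $i$.*

*Proof.* The integrals of positive polynomials over the three intervals $[a_i,a_{i+1}]$ form a convex cone in $\mathbb R^3$. By the Weierstrass theorem, its closure contains the three coordinate rays. Hence, the cone contains the open octant, and there is a polynomial $\varphi$ with $d\varphi/dz>0$ on $\mathbb R$ and $\varphi(a_i)=a'_i$. Each polynomial $(\varphi(z)-a'_i)/(z-a_i)$ is positive on $\mathbb R$, and therefore it is a norm. ∎

### 3.2. Proof of Theorem 2.3

The number of components is a stable birational invariant. By Comessatti's classification [K1, §3], all surfaces with empty real part are birational to each other, and so are all those with one component. It remains to compare $X_a$ and $X_{a'}$.

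Over the open set of $X_a\times\mathbb A^1_{z'}$ where $z\ne a_i$ and $z'\ne a'_i$ for all $i$, consider the variety $Y_{a,a'}$ given by
$$\frac{z'-a'_i}{z'-a'_4}=N(w_i)\,\frac{z-a_i}{z-a_4},\qquad w_i\in R_{\mathbb C/\mathbb R}\mathbb G_m,\quad i=1,2,3.$$
It is a torsor under a torus, hence geometrically integral, of dimension $6$. The formula
$$x'+y'\sqrt{-1}=\Bigl(\frac{z'-a'_4}{z-a_4}\Bigr)^2w_1w_2w_3\,\bigl(x+y\sqrt{-1}\bigr)$$
defines a point $(x',y',z')$ of $X_{a'}$. Together with $w_i\mapsto w_i^{-1}$, it gives an isomorphism $Y_{a,a'}\cong Y_{a',a}$. Thus, it suffices to show that the generic fiber $Y_F$ of $Y_{a,a'}\to X_a$ is rational over $F=\mathbb R(X_a)$. We use a linear projection, as in the study of Châtelet surfaces in [CSS].

Put $K=F(\sqrt{-1})$, $c_i=z-a_i$, and $w_4=1$. Let $\Pi$ be the plane spanned by $(1,1,1,1)$ and $a'$. Eliminating $z'$ identifies $Y_F$ with an open subset of
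$$Z=\bigl\{[w_1:\dots:w_4]\in R_{K/F}\mathbb P^3\bigm|(c_iN(w_i))_i\in\Pi\bigr\}.$$
On $Z\smallsetminus Y_F$ the vector $(c_iN(w_i))_i$ lies on one of five lines in $\Pi$. The map $w\mapsto(c_iN(w_i))_i$ from $\mathbb A^8$ to $\mathbb A^4$ has fibers of dimension $4$, so $\dim(Z\smallsetminus Y_F)\le 1+4-2=3$.

The variety $Z$ is the common zero locus of two linearly independent diagonal Hermitian forms $h_1,h_2$. By 3.1, they have a common zero $e=(g_1(z),\dots,g_4(z))$. No coordinate of $e$ vanishes, so the linear forms $h_j(\,\cdot\,,e)$ are independent over $K$. One has
$$h_j(w+te)=h_j(w)+\operatorname{Tr}_{K/F}\bigl(\bar t\,h_j(w,e)\bigr),\qquad j=1,2.$$
For general $w$, the vanishing of these two expressions is a nondegenerate $F$-linear system for $t\in K$. Hence, $Z$ contains a subvariety that the projection from $e$ maps birationally onto $R_{K/F}\mathbb P^2$. This subvariety is rational of dimension $4$, so it meets $Y_F$ in a dense subset. ∎

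### 3.3. Other real closed fields

Let $R$ be the field of real Puiseux series in a positive infinitesimal $t$. For the behavior of rationality over $R$ see [BP] and [CPS]. The argument below is in the spirit of H.-W. Schülting's work on real places [Sc].

**3.3.1. Proposition.** *The surfaces*
$$X:\ x^2+y^2=(z^2-t^2)(1-z^2),\qquad X':\ x^2+y^2=(z^2-1)(4-z^2)$$
*both have two semialgebraic components, but they are not stably birational over $R$.*

*Proof.* A birational map $X\times\mathbb P^n\dashrightarrow X'\times\mathbb P^n$ induces a bijection of components. Restrict it to $X\times\{\mathrm{pt}\}$ for a general $R$-point, and compose with the coordinate $\pm z$ of $X'$. We obtain $g\in R(X)$ such that $1\le|g|\le2$ and $gz>0$ at all $R$-points of a dense open subset of $X$.

After the substitution $(x,y,z)=t(\xi,\eta,\zeta)$, the surface $X$ reduces to the real hyperboloid $Q:\ \xi^2+\eta^2=\zeta^2-1$. A general real point of $Q$ lifts to an $R$-point of this open subset. Hence, $g$ reduces to a function $\bar g\in\mathbb R(Q)$ with $1\le|\bar g|\le2$ and $\bar g\zeta>0$ at general real points. The first condition shows that $\bar g$ has neither a zero nor a pole along the conic at infinity. The second shows that it changes sign across this conic, a contradiction. ∎

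The existence of a birational map of given degree is a first order condition. By Tarski's principle, for no $n$ can the maps $X_a\times\mathbb P^n\dashrightarrow X_{a'}\times\mathbb P^n$ be chosen of degree bounded independently of $a$ and $a'$.

## 4. Admissible Substitutions

From now on $k\ne\mathbb C$ is a local field, and $(A,\delta)$ is fixed. Let $k_A$ be the splitting field of $A$, and let $L$ be the field generated over $k_A$ by the square roots of all its elements. This is a finite Galois extension of $k$ of even degree. We call $\alpha\in\bar k$ *rich* if $k(\alpha)\supset L$. By Krasner's lemma, this is an open condition.

**4.1. Definition.** A function $\varphi\in k(z)$ is *admissible* for a generator $\theta$ if:

1. $\varphi(\infty)=\infty$, and $\varphi$ has no pole at the points $\theta_i$;
2. the element of $A\otimes A$ whose values are the divided differences $\dfrac{\varphi(\theta_i)-\varphi(\theta_j)}{\theta_i-\theta_j}$ (the derivatives, if $i=j$) is an invertible square;
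3. for each $i$, all solutions of $\varphi(z)=\varphi(\theta_i)$ other than $\theta_i$ are rich.

In this case $\varphi(\theta)$ is again a generator. The smallest equivalence relation under which $\theta$ is equivalent to all such $\varphi(\theta)$ divides the generators into *classes*.

We construct admissible functions by adding poles at rich points. Related devices are used by V. Yanchevskii [Ya] for conic bundles and by J. Kollár [K2] for rational curves over local fields. Fix a nonzero primitive element of $L$, and let $D\in k[z]$ be its minimal polynomial, of degree $m\ge2$.

**4.2. Proposition.** *Each class is open in $A$.*

*Proof.* Fix $\theta$; we can choose $D$ so that $D(\theta)$ is invertible. Given $\theta'\in A$, let $R\in k[z]$ be the polynomial of degree at most $4$ with $R(\theta)=(\theta'-\theta)D(\theta)^3$. Put $\varphi=z+R/D^3$. Then $\varphi(\theta)=\theta'$, and 4.1(1) holds.

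As $\theta'\to\theta$, one has $R\to0$. The divided differences tend to $1$, which gives 4.1(2), because the invertible squares form an open set. The solutions of $\varphi(z)=\theta'_i$ are among the roots of $(z-\theta'_i)D^3+R$. One root is $\theta_i$, and the others tend to roots of $D$. This gives 4.1(3). ∎

**4.3. Proposition.** *The number of classes is finite.*

*Proof.* Let $r(\theta)$ and $d(\theta)$ be the least and the greatest of the distances $|\theta_i-\theta_j|$, $i\ne j$, and put $\mu=r/d\le1$. Suppose that there is an infinite sequence of distinct classes. In each of them choose $\theta$ so that $\mu(\theta)$ exceeds half the supremum of $\mu$ over the class. All limits below are taken along this sequence.

Passing to a subsequence, assume that each ratio $|\theta_i-\theta_j|/r$ either is bounded or tends to infinity. Boundedness defines a partition of $\{1,\dots,5\}$ into $s$ *clusters*, which are permuted by the Galois group.

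*Case 1: $s=1$.* The maps $z\mapsto u^2(z-v)$ with $u\in k^*$, $v\in k$ are admissible. Using them, we can assume that $\operatorname{Tr}\theta=0$ and that $d$ stays between two positive constants. Then a subsequence converges to a generator, contrary to 4.2.

*Case 2: $s\ge2$.* We shall expand all clusters simultaneously. Let $\gamma_c$ be the barycenter of the points of a cluster $c$. Choose $\rho\in k^*$ so that
$$r/|\rho|\to0,\qquad W_{ce}:=(\gamma_c-\gamma_e)/\rho\to\infty\quad\text{for }c\ne e.$$
Fix a square $u\in k$ with $|u|>2$, and put
$$G(w)=u^mD(w/u),\qquad \Phi(w)=\frac{wG(w)}{D(w)}=w+U(w).$$
The roots of $G$ are rich, $U$ is regular at infinity, $\Phi(0)=0$, and the derivative of $\Phi$ at $0$ is $u^m$. Define
$$\varphi(z)=z+\rho\sum_cU\Bigl(\frac{z-\gamma_c}{\rho}\Bigr)\in k(z).$$

In the chart $z=\gamma_c+\rho w$ one has
$$\varphi_c(w):=\frac{\varphi(z)-\varphi(\gamma_c)}{\rho}=\Phi(w)+\sum_{e\ne c}\bigl(U(w+W_{ce})-U(W_{ce})\bigr).$$
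Write $\varphi_c=P_c/D_c$, where
$$D_c(w)=D(w)\prod_{e\ne c}\frac{D(w+W_{ce})}{D(W_{ce})}.$$
Then $D_c\to D$ and $\varphi_c\to\Phi$ pointwise away from the roots of $D$. Since the degrees are bounded, $D_c\to D$ and $P_c\to wG$ coefficientwise.

For $i\in c$, the coordinate $w$ of $\theta_i$ tends to $0$. Hence, 4.1(1) holds eventually, and $\varphi$ moves each $\theta_i$ and each $\gamma_c$ by $O(|\rho|)$. The divided differences tend to $u^m$ for two indices in one cluster, and to $1$ otherwise. The limit is an invertible square in $A\otimes A$, so 4.1(2) holds eventually.

The solutions of $\varphi(z)=\varphi(\theta_i)$ are among the roots of the polynomial
$$\bigl(\varphi(z)-\varphi(\theta_i)\bigr)\prod_cD\Bigl(\frac{z-\gamma_c}{\rho}\Bigr),$$
which has degree $sm+1$. In the chart of a cluster $c$, it is proportional to $P_c-\tau D_c$, where $\tau=(\varphi(\theta_i)-\varphi(\gamma_c))/\rho$. If $i\in c$, then $\tau\to0$, and $m+1$ roots tend to the roots of $wG$. If $i\notin c$, then $\tau\to\infty$, and $m$ roots tend to the roots of $D$. This accounts for all $sm+1$ roots, and the one with $w\to0$ is $\theta_i$.

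Any other root has the form $z=\gamma_c+\rho w$, where $w$ tends to a rich element. An automorphism of $\bar k/k$ is an isometry permuting the barycenters. Hence, far enough in the sequence, an automorphism fixing $z$ fixes $\gamma_c$, and therefore $w$. Thus, $k(z)\supset k(w)\supset L$, and 4.1(3) holds.

So $\varphi$ is eventually admissible. The limits of the divided differences show that
$$r(\varphi(\theta))/r(\theta)\to|u|^m>2,\qquad d(\varphi(\theta))/d(\theta)\to1.$$
Hence, $\mu(\varphi(\theta))>2\mu(\theta)$, contrary to the choice of $\theta$. ∎

## 5. Torsors over a Surface with a Point

In this section $X=X_\theta$, and $F\supset k$ is a field with $X(F)\ne\varnothing$. Points of $X$ are represented by vectors; the choice does not affect classes in $\Gamma(F)$. Since $X$ misses the vertices of the singular quadrics, $\bar q$ is isotropic over each factor of $A_F$. Thus,
$$\bar q\cong\mathbb H\perp a\langle1,-\varepsilon\rangle,\qquad a\in A_F^*,$$
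where $\mathbb H$ is the hyperbolic plane. Let $c_X\in\Gamma(F)$ be the class of $-2a$. By Witt cancellation, it is well defined and compatible with extensions of $F$.

**5.1. Definition.** A polynomial $g\in F[z]$ is *split for $X$* if, up to a nonzero constant, it is a product of norms $N_{F_j/F}(z-t_j)$ of the following kind: $F_j/F$ is finite, $t_j\in F_j$, $p(t_j)\ne0$, and the quadric $q_{t_j}=0$ contains a line defined over $F_j$. The class of $g(\theta)$ in $\Gamma(F)$ is the *value* of $g$.

For example, if $x,y\in X(F)$ are general, then $b_z(x,y)$ is split of degree $1$, since the quadric at its root contains the line $xy$. This root can be kept outside any given finite set.

Embed $F(z)$ in $A_F((\pi))$ by $z=\theta+\pi$.

**5.2. Lemma.** *Let $u_1,u_2,u_3$ be isotropic vectors of $q_z$ over $A_F((\pi))$. Assume that*
$$b_z(u_1,u_2)\,b_z(u_1,u_3)\,b_z(u_2,u_3)=fh^2,$$
*where $f\in A_F[[\pi]]^*$ and $h\in A_F((\pi))^*$. Then $f(0)\equiv c_X$. In particular, $c_X$ is the value of a split cubic polynomial with no roots in a given finite set.*

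*Proof.* Over $A_F((\pi))$ one has $q_z\cong\bar q\perp\langle\delta\pi\rangle$. The vectors $u_1,u_2$ span a hyperbolic plane, whose orthogonal complement is isometric to $a\langle1,-\varepsilon\rangle\perp\langle\delta\pi\rangle$. The projection $u$ of $u_3$ to this complement satisfies
$$q_z(u)=-2\,b_z(u_1,u_3)\,b_z(u_2,u_3)/b_z(u_1,u_2).$$
Hence, the complement represents $-2f$.

Consider one factor of $A_F$. If $\varepsilon$ is a square there, all its nonzero elements are norms. Otherwise, the nonzero values of $a\langle1,-\varepsilon\rangle$ have even valuation and leading coefficient $a$ times a norm, whereas those of $\langle\delta\pi\rangle$ have odd valuation. In both cases $-2f(0)$ is $a$ times a norm. For the last assertion, take three general points of $X(F)$. ∎

**5.3. Proposition.** *Let $x_0\in X(F)$ lie on no line of $X$, and let $g$ be split of odd degree. Let $V$ be the variety given, over a dense open subset of $X$, by*
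$$\lambda N(w)=g(\theta)\,b_\theta(x,x_0),\qquad \lambda\in\mathbb G_m,\quad w\in R_{\tilde A_F/F}\mathbb G_m.$$
*Then $V\times\mathbb P^1\sim\mathbb P^9$ over $F$.*

*Proof.* The blow-up $\tilde X$ of $x_0$ is a smooth cubic surface. The root $\zeta(x)$ of the linear polynomial $b_z(x,x_0)$ defines a conic bundle $\zeta\colon\tilde X\to\mathbb P^1$. Its fiber over $t$ is the conic given by $q_t$ on $x_0^\perp/x_0$. The singular fibers lie over the points $\theta_i$, and their ten components are parametrized by $\operatorname{Spec}\tilde A_F$. Denote by $H$ and $\ell$ the classes of a plane section and of a fiber.

*Step 1: the torsor.* Let $S$ be the kernel of the surjection
$$\mathbb G_m\times R_{\tilde A_F/F}\mathbb G_m\to R_{A_F/F}\mathbb G_m,\qquad(\lambda,w)\mapsto\lambda N(w).$$
Its character group $\widehat S$ is identified with the subgroup of the geometric Picard group of $\tilde X$ generated by the components of the fibers. The quotient by this subgroup is $\mathbb Z$, by the degree on the generic fiber. Thus, $S$ is a torus of dimension $6$, and $H^1(F,S)=\Gamma(F)$ by Hilbert's Theorem 90.

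The divisor of $\theta_i-\zeta$ is the sum of the two components over $\theta_i$ minus the fiber at infinity. Hence, the equation $\lambda N(w)=\theta-\zeta(x)$ extends to an $S$-torsor $\mathcal V$ over $\tilde X$ whose type is, up to sign, the inclusion of $\widehat S$ (cf. [CS2, §§2.3, 2.6]). The variety $V$ is birational to the twist of $\mathcal V$ by $g(\theta)$.

*Step 2: the twist has an $F$-point.* By Witt cancellation, the conic over each $t_j$ in 5.1 has an $F_j$-point. These points give an effective zero-cycle of odd degree on which $\mathcal V$ takes the value $g(\theta)$. On the class $H\cdot\ell$, which is represented by a cycle of degree $2$ in a smooth fiber over an $F$-point, the value of $\mathcal V$ is trivial. By 2.5.3(5) and induction, it suffices to prove the following claim.

*If $Z$ is an effective zero-cycle of degree $d\ge3$ on $\tilde X$, then $Z-H\cdot\ell$ is rationally equivalent to an effective cycle.*

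The argument is that of Colliot-Thélène and D. Coray [CC], [CT]. The cycle $Z$ is given by an $F$-point of the smooth variety $R_{F_1/F}\tilde X$, where $F_1$ is an étale algebra of degree $d$. Specialization preserves effectivity and rational equivalence [Fu, §20.3]. Hence, we can replace $F$ by the function field of this variety and $Z$ by the generic cycle, which consists geometrically of $d$ general points.

Put $j=\lceil d/3\rceil-1$. The system $|H+j\ell|$ is very ample of dimension $3j+3\ge d$, and its smooth members have genus $j+1\le d-2$. Any $d$ general points of a smooth member impose independent conditions on the system. Therefore, $d$ general points of $\tilde X$ lie on a smooth member, and $Z$ lies on a smooth member $C$ defined over the ground field. The divisor $Z-\ell|_C$ has degree $d-2$, so it is equivalent to an effective one by the Riemann–Roch theorem. Since $\ell|_C$ has class $H\cdot\ell$, the claim follows.

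*Step 3: rationality.* By Step 2, the twist is trivial at some point $y\in\tilde X(F)$. Let $\tilde T$ be the universal torsor over $\tilde X$ trivial at $y$. By 2.5.3(5), the twist is isomorphic to $\tilde T/\mathbb G_m$, up to inverting the action of $S$. Hence, $\tilde T\sim V\times\mathbb P^1$. On the other hand, $\tilde T$ is a $\mathbb G_m$-torsor over the pull-back of a universal torsor $T$ over $X$, and $T$ has an $F$-point. So $\tilde T\sim T\times\mathbb P^1\sim\mathbb P^9$ by 2.5.3(1). ∎

## 6. Proof of the Main Theorem

Let $\varphi$ be admissible for $\theta$. Put $\theta'=\varphi(\theta)$ and $X=X_\theta$. Primes denote the objects attached to $X'=X_{\theta'}$.

### 6.1. Comparison of the pencils

By 4.1(2), the forms $\bar q$ and $\bar q'$ are isometric. Hence, we can take $\varepsilon'=\varepsilon$, and the groups $\Gamma(F)$ are the same for both surfaces.

**6.1.1. Lemma.** *The degree of $\varphi$ is odd, and there are $e\in k(z)$ and $v\in\tilde A[z]$ such that*
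$$\varphi(z)-\theta'=(z-\theta)\,e(z)\,N(v(z)).$$

*Proof.* Write $\varphi=P/Q$ with $P,Q$ coprime and $P$ monic; then $\deg P>\deg Q$. One has $P-\theta'Q=(z-\theta)G$ with $G\in A[z]$ monic. By 4.1(2) and (3), all roots of $G$ are rich. Over each factor of $A$, the residue field of an irreducible factor of $G$ therefore contains $\sqrt\varepsilon$, so that $G$ is a norm from $\tilde A[z]$. Take $e=1/Q$.

The polynomial $N_{A/k}G$ has degree $5(\deg\varphi-1)$. Its irreducible factors have degrees divisible by $[L:k]$, which is even. ∎

**6.1.2. Lemma.** *The forms $q_z$ and $q'_{\varphi(z)}$ are similar over $k(z)$.*

*Proof.* We show that the forms $\psi=p(z)\,q_z$ and $\psi'=p'(\varphi(z))\,q'_{\varphi(z)}$ are isometric. Compare their second residues at a closed point $P$ of $\mathbb A^1$.

Let $P$ be a root of $p$. Over the completion at $P$, the element $(\varphi(z)-\theta')/(z-\theta)$ of the extended algebra $A$ is a square, by 4.1(2) and Hensel's lemma. Its norm $p'(\varphi(z))/p(z)$ is a square as well. Hence, $\psi$ and $\psi'$ are isometric over this completion.

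At all other points $\psi$ is unimodular. So is $\psi'$, unless $P$ is a pole of $\varphi$ or a root of $p'(\varphi(z))$. At a pole, $\varphi^{-6}\psi'$ is unimodular. At a root, the residue field contains $L$, and over the completion
$$\psi'\cong\Bigl\langle\,\delta_i\prod_{j\ne i}(\varphi-\theta'_j)\Bigr\rangle_{i=1,\dots,5}.$$
Suppose that $\varphi(P)=\theta'_1$. The first entry is a unit. Each of the other four is $\varphi-\theta'_1$ times a unit with residue in $k_A$, and such a unit is a square. Since $-1$ is also a square, these four entries form a hyperbolic form. Thus, the second residue vanishes.

By 2.5.3(4), the class $\psi-\psi'$ comes from $W(k)$. It is zero, because over $k((1/z))$ both forms are isometric to $\operatorname{Tr}(\delta u^2)$. ∎

### 6.2. The bilinear form

By 6.1.2, there are an invertible linear map $M=M(z)$ over $k(z)$ and $\nu\in k(z)^*$ with $q_z(Mu)=\nu\,q'_{\varphi(z)}(u)$. Write
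$$b_z(u,Mu')=h(z)\,B(z;u,u'),$$
where $h\in k(z)^*$ and the coefficients of the bilinear form $B$ are polynomials in $z$ without a common factor. Let $n$ be their greatest degree. Let $\Sigma\subset\bar k$ be a finite set containing the roots of $p'(\varphi(z))$ (in particular, the $\theta_i$), the poles of $\varphi$, $M$, and $M^{-1}$, and the zeros and poles of $h$ and $e$.

**6.2.1. Lemma.** *There is a dense open set $\Omega\subset X\times X'$ such that, for any field $F\supset k$ and any $(x,x')\in\Omega(F)$, the polynomial $B(z;x,x')$ has degree $n$, has no roots in $\Sigma$, and is split for $X$.*

*Proof.* Both surfaces span $\mathbb P^4$, so a nonzero bilinear form does not vanish identically on $X\times X'$. This gives the first two properties on a dense open set. The pairs $(x,x')$ such that $x$ is proportional to $M(t)x'$ for some $t\notin\Sigma$ form a set of dimension at most $3$; remove its closure. Then, at each root $t$ of $B(z;x,x')$, the vectors $x$ and $M(t)x'$ are independent, isotropic, and orthogonal for $q_t$. They span a line on the quadric $q_t=0$ defined over $F(t)$. ∎

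**6.2.2. Lemma.** *If $g\in F[z]$ is split for $X$ and has no roots in $\Sigma$, there is a polynomial $g'$ of the same degree, split for $X'$, such that $g'(\theta')\equiv g(\theta)$.*

*Proof.* Replace each $t_j$ in 5.1 by $\varphi(t_j)$. The map $M(t_j)$ identifies the two quadrics, so the result is split for $X'$. The values agree by the identity of 6.1.1 evaluated at $z=t_j$. ∎

### 6.3. The torsor on the product

**6.3.1. Proposition.** *One has $X\times\mathbb P^9\sim X'\times\mathbb P^9$.*

*Proof.* Put $F=k(X)$, $F'=k(X')$, and $E=k(X\times X')$, and let $x$ and $x'$ be the generic points of $X$ and $X'$.

The vector $Mx'$ is isotropic for $q_z$ over $F'(z)$, so $X(F')\ne\varnothing$ by 2.5.3(3). The vector $M^{-1}x$ is isotropic for $q'_{\varphi(z)}$ over $F(z)$, which has odd degree over $F(\varphi(z))$. So $X'(F)\ne\varnothing$ as well. By 2.5.3(2), we can choose points $x_0\in X(F')$ and $x'_0\in X'(F)$ that lie on no lines and satisfy $(x_0,x')\in\Omega$ and $(x,x'_0)\in\Omega$. The classes $c=c_X$ and $c'=c_{X'}$ in $\Gamma(E)$ come both from $\Gamma(F)$ and from $\Gamma(F')$.

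Let $\Theta\in A_E^*$ represent the class $c^nB(\theta;x,x')$. Let $Y$ be a $k$-variety over $X\times X'$ whose generic fiber is the torsor
$$\lambda N(w)=\Theta.$$
Its birational type depends only on the class of $\Theta$ in $\Gamma(E)$. We describe its two projections.

*Projection to $X'$.* Lemma 5.2, applied to $x$, $x_0$, $Mx'$, gives
$$b_\theta(x,x_0)\,B(\theta;x,x')\,B(\theta;x_0,x')\equiv c.$$
Therefore,
$$\Theta\equiv b_\theta(x,x_0)\cdot c^{n+1}B(\theta;x_0,x').$$
By 5.2 and 6.2.1, the second factor is the value of a polynomial over $F'$ that is split for $X$ and has odd degree $3(n+1)+n$. Proposition 5.3 applies to the generic fiber of $Y\to X'$ and gives $Y\times\mathbb P^1\sim X'\times\mathbb P^9$.

*Projection to $X$.* By 4.1(2), $\pi'=\varphi(\theta+\pi)-\theta'$ is a uniformizer, so $A_E((\pi'))=A_E((\pi))$. Hence, Lemma 5.2 for $X'$ applies to the isotropic vectors $x'$, $x'_0$, $M^{-1}x$ of $q'_{\varphi(z)}$. Since
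$$b'_{\varphi(z)}(u',M^{-1}x)=\nu^{-1}h\,B(z;x,u'),$$
it gives
$$b'_{\theta'}(x',x'_0)\,B(\theta;x,x')\,B(\theta;x,x'_0)\equiv c'.$$
Therefore,
$$\Theta\equiv b'_{\theta'}(x',x'_0)\cdot c'\cdot c^nB(\theta;x,x'_0).$$
By 5.2 and 6.2.1, the class $c^nB(\theta;x,x'_0)$ is the value of a polynomial over $F$ of degree $4n$ that is split for $X$ and has no roots in $\Sigma$. By 6.2.2, it is also the value of a polynomial of degree $4n$ split for $X'$. Multiplying by a split cubic with value $c'$, we obtain a split polynomial of odd degree. Proposition 5.3, applied to $X'$ over $F$, gives $Y\times\mathbb P^1\sim X\times\mathbb P^9$. ∎

### 6.4. Proof of Theorem 2.2

Over $\mathbb C$ all the surfaces are rational, so let $k\ne\mathbb C$. There are finitely many pairs $(A,\delta)$, and by 4.3 each has finitely many classes of generators. By 6.3.1, the birational type of $X_\theta\times\mathbb P^9$ is constant on each class. This proves the finiteness.

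For the openness, consider the map
$$(g,\theta')\mapsto\bigl(\operatorname{Tr}(\delta\,(gu)^2),\ \operatorname{Tr}(\delta\theta'\,(gu)^2)\bigr)$$
from $\mathrm{GL}_k(A)\times A$ to the space of pairs of quadratic forms. Both spaces have dimension $30$. In diagonal coordinates over $\bar k$ one sees that the differential at $(1,\theta)$ is invertible, because the $\theta_i$ are distinct. By the inverse function theorem, every surface close to $X_\theta$ is isomorphic to $X_{\theta'}$ with $\theta'$ close to $\theta$. It remains to apply 4.2 and 6.3.1. ∎

## References

[BCSS] A. Beauville, J.-L. Colliot-Thélène, J.-J. Sansuc, P. Swinnerton-Dyer, *Variétés stablement rationnelles non rationnelles*, Ann. of Math. 121 (1985), 283–318.

[BP] O. Benoist, A. Pirutka, *On the rationality of some real threefolds*, J. Inst. Math. Jussieu 25 (2026), 1555–1577.

[BM] J. Blanc, F. Mangolte, *Geometrically rational real conic bundles and very transitive actions*, Compos. Math. 147 (2011).

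[Br] A. Brumer, *Remarques sur les couples de formes quadratiques*, C. R. Acad. Sci. Paris 286 (1978).

[CT] J.-L. Colliot-Thélène, *Zéro-cycles sur les surfaces de del Pezzo*, Enseign. Math. 66 (2020), 447–487.

[CC] J.-L. Colliot-Thélène, D. Coray, *L'équivalence rationnelle sur les points fermés des surfaces rationnelles fibrées en coniques*, Compositio Math. 39 (1979).

[CPS] J.-L. Colliot-Thélène, A. Pirutka, F. Scavia, *Variétés réelles semi-algébriquement connexes non stablement rationnelles*, J. Éc. polytech. Math. 13 (2026), 1061–1098.

[CS1] J.-L. Colliot-Thélène, J.-J. Sansuc, *La R-équivalence sur les tores*, Ann. Sci. École Norm. Sup. 10 (1977).

[CS2] J.-L. Colliot-Thélène, J.-J. Sansuc, *La descente sur les variétés rationnelles, II*, Duke Math. J. 54 (1987).

[CSS] J.-L. Colliot-Thélène, J.-J. Sansuc, P. Swinnerton-Dyer, *Intersections of two quadrics and Châtelet surfaces, I, II*, J. Reine Angew. Math. 373, 374 (1987).

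[Co] A. Comessatti, *Fondamenti per la geometria sopra le superficie razionali dal punto di vista reale*, Math. Ann. 73 (1912).

[El] A. Elagin, *A categorical Torelli theorem for quartic del Pezzo surfaces*, arXiv:2603.26579.

[Fu] W. Fulton, *Intersection Theory*, Springer, 1984.

[K1] J. Kollár, *Real algebraic surfaces*, arXiv:alg-geom/9712003.

[K2] J. Kollár, *Rationally connected varieties over local fields*, Ann. of Math. 150 (1999).

[La] T. Y. Lam, *Introduction to Quadratic Forms over Fields*, Amer. Math. Soc., 2005.

[Ma] Yu. I. Manin, *Cubic Forms*, 2nd ed., North-Holland, 1986.

[STZ] F. Scavia, Yu. Tschinkel, Zh. Zhang, *Stably irrational universal torsors over geometrically rational surfaces*, arXiv:2612.51127.

[Sc] H.-W. Schülting, *On real places of a field and their holomorphy ring*, Comm. Algebra 10 (1982).

[ST] C. Shramov, A. Trepalin, *Birational geometry of del Pezzo surfaces of degree 4*, arXiv:2512.19660.

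[TZ] Yu. Tschinkel, Zh. Zhang, *Universal torsors over quartic del Pezzo surfaces and stable rationality*, arXiv:2608.20029.

[Ya] V. I. Yanchevskii, *K-unirationality of conic bundles and splitting fields of simple central algebras*, Dokl. Akad. Nauk BSSR 29 (1985).
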